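# Second order survival asymptotics and Gaussian limit for a one-dimensional particle among diffusing traps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Brownian particle on the line which is killed by a Poisson cloud of Brownian traps with density $\nu$. Its probability of surviving until time $t$ is known to be $\exp(-\nu\sqrt{8t/\pi}+O(t^{1/3}))$. We prove that the correction is equivalent to a negative constant times $t^{1/3}$, and we express this constant through the two-sided three-dimensional Bessel process. We then find the limit law of a surviving particle. Its final position is asymptotically Gaussian with variance $\frac{\sqrt{\pi/2}}{8\nu\log 2}\sqrt t\,\log t$, whatever its own diffusivity. This confirms the exponent $1/4$ predicted by Anton, Blythe and Bray, and shows that the power law carries a logarithmic factor. More generally, local averages of the trajectory converge to a Brownian motion in logarithmic time.

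## 1 Introduction

Let $X$ be a Brownian motion on $\mathbb R$ started at $0$, with variance $\kappa>0$ per unit time and law $\mathbf P$. We call it the *particle*. *Traps* start from the points of a Poisson process of intensity $\nu>0$ and move as independent standard Brownian motions. The particle dies when it meets a trap.

Write $Y$ for a standard Brownian motion with law $\mathbb P$, and $\mathcal R_t(x)=\{x_s:s\le t\}$ for the range of a path. A trap with initial position $y$ and displacement $Y$ meets the particle before time $t$ exactly when $y\in\mathcal R_t(X-Y)$. Hence the survival probability, and the law of the particle given survival, are
$$Z_t=\mathbf E\big[e^{-\nu\mathbb E|\mathcal R_t(X-Y)|}\big],\qquad d\mathbf P_t=\frac1{Z_t}e^{-\nu\mathbb E|\mathcal R_t(X-Y)|}\,d\mathbf P .$$
So $\mathbf P_t$ is a polymer measure with a range penalty, and $Z_t$ is its partition function. At first order the particle does as well as an immobile target.

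**Theorem 1.1** ([10], see also [12, 21]). *There is a constant $C$ such that, for $t\ge1$,*
$$-Ct^{1/3}\le \log Z_t+\nu\sqrt{8t/\pi}\le 0 .$$

Our aim is to determine the next term of $\log Z_t$ and the limit law of $X_t$ under $\mathbf P_t$. We will obtain
$$\log Z_t=-\nu\sqrt{8t/\pi}-(\mathsf c+o(1))\,t^{1/3},\qquad X_t\approx \sigma\, t^{1/4}\sqrt{\log t}\;\mathcal N(0,1),$$
with constants $\mathsf c,\sigma>0$.

Throughout, $\|\cdot\|_p$ is the norm of $L^p(\mathbf P_t)$. Constants $c,C$ may depend on $\nu,\kappa$ and on fixed exponents, but not on $t$.

### 1.1 About the predictions for the model

Both questions were raised in the physics literature on the trapping reaction $A+B\to B$. Anton and Bray [1] improved the lower bound on $Z_t$ for small $\kappa$, and gave numerical evidence that the correction is really of order $t^{1/3}$. Anton, Blythe and Bray [2] studied the endpoint within the quadratic approximation of [11], again for small $\kappa$, and predicted $\mathbf E_t[X_t^2]\propto t^{1/2}$.

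On the rigorous side, Öz [20] proved that $\max_{s\le t}|X_s|$ lies between the orders $t^{1/3}$ and $t^{5/11}$. This followed the lattice bound $t^{11/24+\varepsilon}$ of Athreya, Drewitz and Sun [3]. To our knowledge, the literature contains neither the constant in the correction nor a limit law for $X_t$.

### 1.2 Convergence of the survival probability

Let $\mathbf B$ be a two-sided three-dimensional Bessel process (BES$_3$): the processes $(\mathbf B_r)_{r\ge0}$ and $(\mathbf B_{-r})_{r\geq 0}$ are independent BES$_3$ started at $0$. Extend $X$ to a two-sided Brownian motion. For $K,\theta>0$, set
$$\Psi_K(x;s)=\mathbb E\max_{|r|,|r'|\le K}\{x_{s+r}-x_{s+r'}-\mathbf B_r-\mathbf B_{r'}\},$$
$$F_K(\theta)=-\lim_{T\to\infty}\frac1T\log\mathbf E\exp\Big(-\theta\int_0^T\Psi_K(X;s)\,ds\Big).$$

**Theorem 1.2.** *The limit $\mathsf f=\mathsf f(\kappa)=\lim_{K\to\infty}F_K(1)$ exists and satisfies $0<\mathsf f\le\frac32(\pi^2\kappa)^{1/3}$. For all $\nu,\kappa>0$,*
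$$\lim_{t\to\infty}\frac1{t^{1/3}}\Big(\log Z_t+\nu\sqrt{8t/\pi}\Big)=-\mathsf f\,\Big(\frac\nu\pi\Big)^{2/3}\frac{\Gamma(2/3)^2}{\Gamma(4/3)} .$$

**Heuristic.** A small path $x$ changes the maximum of $Y+x$ only through its values near the time $\tau$ at which $Y$ is maximal. Seen from $\tau$, the trap looks like $-\mathbf B$. Around time $s$, the particle therefore pays $\Psi_\infty(x;s)$ at a rate $\theta$ equal to $\nu$ times the arcsine density of $\tau$. By scaling, the local free energy is $\mathsf f\theta^{2/3}$, and it remains to integrate over $s$.

### 1.3 Convergence of the trajectory

The natural clock for the surviving particle is
$$\mathsf v(s)=\log\frac{s}{t-s},\qquad\text{with inverse}\qquad \mathsf s(v)=\frac t{1+e^{-v}} .$$
Fix a smooth, compactly supported probability density $\chi$. For $\alpha\in(0,1]$, define
$$X^\chi(\alpha)=\int X_{\mathsf s(v+(\alpha-\frac12)\log t)}\,\chi(v)\,dv .$$
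For $\alpha\le\frac12$ this averages $X$ over times of order $t^{1/2+\alpha}$. For $\alpha\ge\frac12$ it averages over times at distance of order $t^{3/2-\alpha}$ from $t$.

**Theorem 1.3.** *Let $\nu,\kappa>0$ and $\sigma^2=\dfrac{\sqrt{\pi/2}}{8\nu\log2}$. Under $\mathbf P_t$, as $t\to\infty$, the following hold.*

*(i) The total variation distance between the law of $X_t/(\sigma t^{1/4}\sqrt{\log t})$ and $\mathcal N(0,1)$ is $O(1/\sqrt{\log t})$. All moments converge, and in particular*
$$\mathbf E_t[X_t^2]\sim\sigma^2\sqrt t\,\log t .$$

*(ii) The process $\big(X^\chi(\alpha)/(\sigma t^{1/4}\sqrt{\log t})\big)_{0<\alpha\le1}$ converges to a standard Brownian motion in the sense of finite-dimensional distributions. Moreover $\|X^\chi(1)-X_t\|_2\le Ct^{1/4}$.*

**Remark.** Giving the traps a radius multiplies $Z_t$ by a constant and leaves $\mathbf P_t$ unchanged. Any other trap diffusivity is covered by rescaling time.

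**Heuristic.** In the variable $v$, the quadratic approximation of the mean range is translation invariant and has an exponentially decaying kernel. On large scales it is therefore a multiple of $t^{-1/2}\int x'(v)^2dv$, the action of a Brownian motion. This description breaks down within distance $\sqrt t$ of either end of $[0,t]$, which leaves a $v$-interval of length $\log t$.

### 1.4 Comments on the results

**The path seen from its maximum.** Our starting point is taken from Bouchot [6], who expands the partition function of a range-penalized polymer in a random field beyond its leading order. There, a Brownian path is recentred at its maximizer, split into two meanders, and replaced locally by a two-sided BES$_3$. In [6] that path is built from the field; here it is the trajectory of a trap. The Bessel limit gives Theorem 1.2. The exact law of the meanders gives the clock $\mathsf v$ and the constant $\sigma$.

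**The size of the nonlinear terms.** Theorem 1.3 is not perturbative in $\kappa$. The corrections to the quadratic approximation are governed by the local oscillations of $X$, for which our bound in the bulk is $t^{1/3}$, far above the scale of $X_t$. We show that their total effect is only $O(t^{1/4})$.

**What is not proved.** We treat Brownian motions with instantaneous killing. The proofs use convexity, and they do not cover lattice models or soft traps. We have no closed formula for $\mathsf f$, and we do not claim tightness in Theorem 1.3(ii).

### 1.5 Related works

**Link with two-species annihilation.** The order $\sqrt t$ of $\log Z_t$ goes back to Bramson and Lebowitz [8]. The lattice model and its open questions are reviewed in [4]. The functional $\Delta_t$ below appears in [3], where it is bounded from below in order to prove subdiffusivity.

**Link with the polymer penalized by its range.** The upper bound on $\mathsf f$ is the free energy constant for static traps, which is also the first order term in [6].

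**Link with log-concave path measures.** The Gaussian correlation inequality was used for the polaron by Sellke [23]. Deriving concentration from a convexity defect and the Prékopa–Leindler inequality is an idea of Maurey [18].

### 1.6 Outline of the paper

Section 2 proves Theorem 1.2. Section 3 establishes an auxiliary moment estimate for the increments of $X$. Section 4 proves Theorem 1.3 by integration by parts and Stein's method. Appendix A contains the estimates on the Brownian meander.

## 2 Second order expansion of the survival probability

### 2.1 The partition function seen from the maximum of a trap

For a continuous path $x$, put
$$M(x)=\mathbb E\max_{[0,t]}(Y+x),\qquad \Delta_t(x)=M(x)+M(-x)-2M(0).$$
The range is an interval and $Y$ is symmetric, so $\mathbb E|\mathcal R_t(x-Y)|=M(x)+M(-x)$. Since $2M(0)=\sqrt{8t/\pi}$,
$$Z_t=e^{-\nu\sqrt{8t/\pi}}\,\mathbf E[e^{-\nu\Delta_t(X)}],\qquad d\mathbf P_t\propto e^{-\nu\Delta_t}\,d\mathbf P. \tag{2.1}$$

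Let $\tau$ be the maximizer of $Y$ on $[0,t]$, and set
$$D_r=Y_\tau-Y_r,\qquad \psi(x)=\max_{r\le t}(x_r-x_\tau-D_r)\ge0 .$$
Then
$$\max(Y+x)=Y_\tau+x_\tau+\psi(x),\qquad \Delta_t(x)=\mathbb E[\psi(x)+\psi(-x)]. \tag{2.2}$$
The time $\tau$ has density $\varrho_t(s)=1/(\pi\sqrt{s(t-s)})$. Under $\mathbb P_s=\mathbb P(\cdot\mid\tau=s)$, the processes $(D_{s-r})_r$ and $(D_{s+r})_r$ are independent Brownian meanders of durations $s$ and $t-s$, see [15].

### 2.2 Consequences of convexity

The function $M$ is convex, so $\Delta_t$ is convex and even. The measure $\mathbf P_t$ is invariant under $x\mapsto-x$ and under the time reversal $x\mapsto x_{t-\cdot}-x_t$. We use four known facts.

**(C1)** *Prékopa–Leindler inequality* [5, 14]. If $f,g,h\ge0$ are Borel functions of the path with $h(\frac{x+x'}2)^2\ge f(x)g(x')$ for all $x,x'$, then $(\mathbf Eh)^2\ge\mathbf Ef\,\mathbf Eg$. Also, continuous linear functionals of $X$ have log-concave laws under $\mathbf P_t$.

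**(C2)** *Gaussian correlation inequality* [22]. If $f,g\ge0$ are even and have closed convex superlevel sets, then $\mathbf E[fg]\ge\mathbf Ef\,\mathbf Eg$. Consequently $\mathbf E_tG\le\mathbf EG$ for every continuous even convex $G\geq 0$. In particular, for every interval $I\subset[0,t]$,
$$\|X_s-X_u\|_2\le\sqrt{\kappa|s-u|},\qquad \|\operatorname{osc}_IX\|_p\le C_p\sqrt{|I|}. \tag{2.3}$$

**(C3)** A centred log-concave real random variable with standard deviation $a$ has density at most $1/a$, and $L^p$ norm at most $C_pa$, see [17].

**(C4)** *Brascamp–Lieb inequality* [9, 14]. Let $G$ be Lipschitz for the uniform norm, and write its derivative in the direction $g$ as $\int\nabla_rG\,g'(r)\,dr$. Then $\operatorname{Var}_{\mathbf P_t}(G)\le\kappa\,\mathbf E_t\int_0^t(\nabla_rG)^2dr$.

### 2.3 Convergence of the log partition function

**Lemma 2.1.** *The limit $F_K(\theta)$ exists, and it increases to $\mathsf f\,\theta^{2/3}$ as $K\to\infty$. Moreover $0<\mathsf f\le\frac32(\pi^2\kappa)^{1/3}$.*

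*Proof.* The function $\Psi_K(\cdot\,;s)$ is nonnegative, even, convex and nondecreasing in $K$. It depends only on the increments in $[s-K,s+K]$. By (C2) and stationarity of increments, the expectation defining $F_K$ is supermultiplicative in $T$, so the limit exists. Rescaling space by $\theta^{-1/3}$ and time by $\theta^{-2/3}$ gives $F_K(\theta)=\theta^{2/3}F_{K\theta^{2/3}}(1)$.

If $X$ stays in an interval of length $w$, then $\Psi_K\le w$. Hence $F_K(1)\le w+\pi^2\kappa/(2w^2)$, and we choose $w^3=\pi^2\kappa$. Finally, the variables $\int_0^1\Psi_K(X;s+j(2K+1))\,ds$, $j\in\mathbb N$, are i.i.d., nonnegative and not almost surely zero. This gives $F_K(1)>0$. ∎

*Proof of Theorem 1.2.* Put $n=t^{1/3}$, and rescale space by $n$ and time by $n^2$. The horizon becomes $n$. By (2.1) and (2.2), we must find the limit of
$$L_n=-\frac1n\log\mathbf E\exp\Big(-\int_0^n\theta(s/n)\,\Phi(X;s)\,ds\Big),\qquad \theta(v)=\frac{\nu}{\pi\sqrt{v(1-v)}},$$
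where, with horizon $n$,
$$\Phi(x;s)=\mathbb E_s\max_{r,r'\in[0,n]}\{x_r-x_{r'}-D_r-D_{r'}\}.$$

Fix $\delta\in(0,\frac12)$. Let $s\in[\delta n,(1-\delta)n]$ and $K<\delta n$. By Lemma A.1(i), the meanders can be coupled below $\mathbf B$, so
$$\Phi(x;s)\ge\Psi_K(x;s). \tag{2.4}$$
Now suppose $\max_{[0,n]}|x|\le A$. The maximum defining $\Phi$ is then at most $2A$. It is attained in $[s-K,s+K]^2$ unless $D\le2A$ somewhere outside $[s-K,s+K]$. Lemma A.1(i) and (ii) give
$$\Phi(x;s)\le\Big(1-\frac K{\delta n}\Big)^{-1}\Psi_K(x;s)+\frac{CA^2}{\sqrt K}. \tag{2.5}$$

Split $[\delta,1-\delta]$ into $N$ equal intervals $Q_i$. Let $\theta_i^-$ and $\theta_i^+$ be the minimum and maximum of $\theta$ on $Q_i$.

*Lower bound.* Use (2.4), and discard a layer of width $K$ at both ends of each $nQ_i$. The remaining integrals are independent, so
$$\liminf_n L_n\ge\sum_i|Q_i|\,F_K(\theta_i^-).$$
Let $K\to\infty$, then $N\to\infty$, then $\delta\to0$. This gives $\liminf L_n\ge\mathsf f\int_0^1\theta^{2/3}$.

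*Upper bound.* Restrict the expectation to $\{\max_{[0,n]}|X|\le A\}$, an event of probability at least $ce^{-Cn/A^2}$. Use (2.5) on $[\delta n,(1-\delta)n]$ and $\Phi\le2A$ elsewhere. By (C2), the expectation of the resulting product is at least the product of the expectations. Thus, for every $\varepsilon>0$,
$$\limsup_n L_n\le\mathsf f\sum_i|Q_i|\big((1+\varepsilon)\theta_i^+\big)^{2/3}+C\Big(\frac1{A^2}+\frac{A^2}{\sqrt K}+A\sqrt\delta\Big).$$
Let $\varepsilon\to0$, $K\to\infty$, $N\to\infty$, $\delta\to0$ and $A\to\infty$, in this order. We conclude with $\int_0^1\theta^{2/3}=(\nu/\pi)^{2/3}\Gamma(2/3)^2/\Gamma(4/3)$. ∎

## 3 A moment estimate for the trajectories

The following bound is the input needed for the error terms of Section 4.

**Proposition 3.1.** *For all $0\le s<u\le t$, we have $\|X_u-X_s\|_2\le C(tu)^{1/6}$.*

It rests on two lemmas. Write $H_s(R)=\max\{|X_r-X_s|:r\in[0,t],\ |r-s|\le R\}$.

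**Lemma 3.2.** *Let $a,\ell>0$, and suppose that $\|X_r-X_{r'}\|_2\le a\,(1+(r\vee r')/\ell)^{1/6}$ for all $r,r'\in[0,t]$. Then for $s\le\ell$, $p\ge1$ and $\varepsilon>0$,*
$$\|H_s(R)\|_p\le C_{p,\varepsilon}\min\big\{\sqrt R,\ a\,(1+R/\ell)^{1/6}(1+R/a^2)^\varepsilon\big\}.$$

*Proof.* The first bound is (2.3). For the second, cover the window by at most $2+2R/a^2$ intervals of length at most $a^2$. On each of them, (C3) and (2.3) bound the $L^q$ norm of $\max|X_r-X_s|$ by $C_qa(1+R/\ell)^{1/6}$. Sum the $q$-th powers, with $q=p\vee\varepsilon^{-1}$. ∎

Given $s<u$, $\lambda>0$ and $\eta\in(0,1]$, put $T_0=\eta\lambda^2$. Call a path $x$ *regular* if
$$|x_r-x_o|\le\lambda\,(|r-o|/T_0)^{1/4}\qquad\text{for all } r\in[0,t] \text{ and } o\in\{s,u\}.$$

**Lemma 3.3.** *Suppose that $u-s\ge4T_0$, that $z$ and $f$ are regular, and that $f_u-f_s\ge5\lambda$. Then*
$$\mathcal D(z,f):=M(z+f)+M(z-f)-2M(z)\ge c_\eta\,\lambda^3/\sqrt{tu}.$$

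*Proof of Proposition 3.1.* Let $\mathcal K=\sup_{s<u}\|X_u-X_s\|_2/(tu)^{1/6}$, which is finite by (2.3). Choose $s<u$ such that
$$a:=\|X_u-X_s\|_2\ge\tfrac12\mathcal K\,(tu)^{1/6}.$$
Lemma 3.2 then applies with the parameters $2a$ and $\ell=u$. Moreover $a^2\le\kappa(u-s)$ by (2.3). Summing over $R=2^ka^2$, with $\varepsilon=1/24$, we get for $o\in\{s,u\}$
$$\Big\|\sup_r\frac{|X_r-X_o|}{|r-o|^{1/4}}\Big\|_1\le C\sqrt a\,\sum_{k\in\mathbb Z}\min(2^{k/4},2^{-k/24})\le C\sqrt a .$$

Take $\lambda=a/20$, and note that $\lambda T_0^{-1/4}=\sqrt\lambda\,\eta^{-1/4}$. We can therefore fix $\eta$, depending only on $\kappa$, so that $4T_0\le u-s$ and $X$ is regular with $\mathbf P_t$-probability at least $7/8$. By (C3) and symmetry, $\mathbf P_t(X_u-X_s\ge a/4)\ge1/4$. So the set
$$A=\{x\text{ regular}:\ x_u-x_s\ge5\lambda\}$$
has probability at least $1/8$, and so does $-A$.

For $x\in A$ and $x'\in-A$, the paths $z=\frac{x+x'}2$ and $f=\frac{x-x'}2$ satisfy the assumptions of Lemma 3.3. Since $\mathcal D\ge0$,
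$$\Delta_t(x)+\Delta_t(x')-2\Delta_t(z)=\mathcal D(z,f)+\mathcal D(-z,-f)\ge ca^3/\sqrt{tu}.$$
Apply (C1) to $\mathbf 1_Ae^{-\nu\Delta_t}$, $\mathbf 1_{-A}e^{-\nu\Delta_t}$ and a multiple of $e^{-\nu\Delta_t}$. We obtain
$$\tfrac1{64}\le\mathbf P_t(A)\,\mathbf P_t(-A)\le\exp(-c\nu a^3/\sqrt{tu}).$$
Hence $a\le C(tu)^{1/6}$, and so $\mathcal K\le2C$. ∎

*Proof of Lemma 3.3.* In this proof constants depend only on $\eta$. Put $W=Y+z$. For an interval $I$, let $\tau_I$ be the first maximizer of $W$ on $I$. Let $E_I$ be the event that

- $\max_IY$ exceeds the values of $Y$ at both endpoints of $I$ by more than $9\sqrt{|I|/\eta}$, and
- $\operatorname{osc}_IY\le18\sqrt{|I|/\eta}$.

Both $\tau_I$ and $E_I$ depend only on the increments of $Y$ in $I$, and $\mathbb P(E_I)$ is a positive constant. Set $\langle f\rangle_I=\mathbb E[f_{\tau_I}\mid E_I]$.

*Step 1: two competing maxima.* Let $T_0\le T\le u$. Let $I=[b_1,b_2]$ and $I'=[b_3,b_4]$ be subintervals of $[s,u]$ with lengths in $[T/2,T]$ and with $b_3-b_2\in[T/2,5T]$. Assume that both lie within distance $8T$ of the same point $o\in\{s,u\}$. We claim that
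$$\mathcal D(z,f)\ge c\,\frac{\sqrt T}{\sqrt{tu}}\,\big(\langle f\rangle_I-\langle f\rangle_{I'}\big)^2. \tag{3.1}$$

Put $k=2\sqrt{T/\eta}$, and let $d(r)$ be the distance from $r$ to $[b_1,b_4]$. Regularity gives
$$|z_r-z_o|\vee|f_r-f_o|\le k\,(1+d(r)/T)^{1/4}.$$
Let $O$ be the event that the following three conditions hold:

- $Y_r-Y_{b_1}\le 2k-k(1+d(r)/T)^{1/4}$ for $r\le b_1$;
- $Y_r-Y_{b_4}\le 2k-k(1+d(r)/T)^{1/4}$ for $r\ge b_4$;
- on $[b_2,b_3]$, the path $Y$ exceeds its linear interpolation by at most $k$.

These conditions are independent, and $b_1\le u$. By Lemma A.2 and scaling, $\mathbb P(O)\ge cT/\sqrt{tu}$.

On $O$, we have $W\le\max_iY_{b_i}+z_o+2k$ outside $I\cup I'$. On $E_I\cap E_{I'}$, the maximum of $W$ over $I\cup I'$ exceeds this level, because $9\sqrt{T/2\eta}>3k$. So on the intersection of the three events, $\max W=W_{\tau_I}\vee W_{\tau_{I'}}$. Writing $\Gamma=W_{\tau_{I'}}-W_{\tau_I}$ and $\delta=f_{\tau_{I'}}-f_{\tau_I}$, we get there
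$$\max(W+f)+\max(W-f)-2\max W\ge(|\delta|-|\Gamma|)_+ . \tag{3.2}$$
The left-hand side is always nonnegative, and its mean is $\mathcal D(z,f)$.

The Gaussian variable $Y_{b_3}-Y_{b_2}$ is independent of $O$ and of the increments in $I$ and $I'$. The variable $\Gamma$ is this Gaussian plus a function of those increments, which is bounded by $C\sqrt T$ on $E_I\cap E_{I'}$. Also $|\delta|\le2k$. So the conditional density of $\Gamma$ on $[-|\delta|,|\delta|]$ is at least $c/\sqrt T$. Integrating (3.2) yields
$$\mathcal D(z,f)\ge c\,\mathbb P(O)\,T^{-1/2}\,\mathbb E[\delta^2\mid E_I\cap E_{I'}],$$
and (3.1) follows from Jensen's inequality.

*Step 2: a chain from $s$ to $u$.* Let $T_j=2^jT_0$, and let $j_*$ be the largest index with $4T_{j_*}\le u-s$. Put $I_j=s+T_j[1,\frac32]$ and $I_j'=u-T_j[1,\frac32]$. Step 1 applies with $T=T_j$ to the pairs $(I_j,I_{j+1})$ and $(I'_{j+1},I'_j)$ for $j<j_*$. It also applies to $(I_{j_*},I'_{j_*})$ with $T=T_{j_*}$.

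By regularity, $\langle f\rangle_{I_0}$ is within $2\lambda$ of $f_s$, and $\langle f\rangle_{I_0'}$ is within $2\lambda$ of $f_u$. Therefore
$$\lambda\le\langle f\rangle_{I'_0}-\langle f\rangle_{I_0}\le C\big(\mathcal D(z,f)\sqrt{tu}\big)^{1/2}\sum_{j\ge0}T_j^{-1/4}\le C\big(\mathcal D(z,f)\sqrt{tu}/\lambda\big)^{1/2}. \qquad ∎$$

## 4 Proof of Theorem 1.3

Assume $t\ge16$, and set
$$t_0=\sqrt t,\qquad v_0=\mathsf v(t-t_0)=\log(\sqrt t-1),$$
$$m_t=4\log2\,\sqrt{\frac{2}{\pi t}},\qquad J(w)=\frac{\arcsin(e^{-|w|/2})}{2\pi\log2}.$$
Then $1/(2\nu m_t)=\sigma^2\sqrt t$. The function $J$ is a probability density, because $\int_0^1x^{-1}\arcsin x\,dx=\frac\pi2\log2$, and $J(w)\le Ce^{-|w|/2}$. For a function $F$ on $(0,t)$, write
$$\overline F(v)=\int F(\mathsf s(v+w))\,J(w)\,dw .$$

Proposition 3.1 and its time-reversed version give
$$\|X_{\mathsf s(v)}\|_2\le Ct^{1/4}e^{(v+v_0)/6},\qquad \|X_t-X_{\mathsf s(v)}\|_2\le Ct^{1/4}e^{(v_0-v)/6}. \tag{4.1}$$
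It follows that
$$\|\overline X(v)\|_2\le Ct^{1/4}\ \text{ for } v\le-v_0,\qquad \|\overline X(v)-X_t\|_2\le Ct^{1/4}\ \text{ for } v\ge v_0. \tag{4.2}$$

### 4.1 Integration by parts and Gaussian limit

For a Lipschitz function $g$ with $g(0)=0$, let $\partial_g$ be the derivative in the direction $g$, and put
$$\mathcal S(g)=\frac1\kappa\int_0^tg'\,dX+\nu\,\partial_g\Delta_t(X).$$
Let $\mathcal L$ be a continuous linear functional, and let $\varphi$ be a bounded $C^1$ function with bounded derivative. Differentiating the Cameron–Martin formula for $X$ gives
$$\mathcal L(g)\,\mathbf E_t[\varphi'(\mathcal L(X))]=\mathbf E_t[\varphi(\mathcal L(X))\,\mathcal S(g)]. \tag{4.3}$$
We use the directions
$$g_v(s)=\int_0^s\mathsf v'(u)\,\mathbf 1\{-v_0\le\mathsf v(u)\le v\wedge v_0\}\,du,\qquad v\in\mathbb R .$$
The theorem comes from the fact that $\mathcal S(g_v)$ is almost linear in $X$.

**Proposition 4.1.** *Uniformly in $v\in\mathbb R$, we have $\|\mathcal S(g_v)-2\nu m_t\overline X(v)\|_1\le Ct^{-1/4}$.*

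*Proof of Theorem 1.3.* Suppose that a pair $(\mathcal L,g)$ satisfies
$$\|\mathcal S(g)-2\nu m_t\,\mathcal L(X)\|_1\le Ct^{-1/4},\qquad \mathcal L(g)>0. \tag{4.4}$$
Put $U=\mathcal L(X)/(\sigma t^{1/4}\sqrt{\mathcal L(g)})$. Then (4.3) gives
$$\big|\mathbf E_t[\varphi'(U)-U\varphi(U)]\big|\le C\|\varphi\|_\infty/\sqrt{\mathcal L(g)} .$$
For a continuous $h:\mathbb R\to[0,1]$, Stein's equation $\varphi'(x)-x\varphi(x)=h(x)-\mathbb Eh(\mathcal N(0,1))$ has a $C^1$ solution with $\|\varphi\|_\infty\le\sqrt{\pi/2}$ and $\|\varphi'\|_\infty\le2$, see [19, Ch. 3]. Hence the law of $U$ is within total variation distance $C/\sqrt{\mathcal L(g)}$ of $\mathcal N(0,1)$.

*Part (i).* Take $\mathcal L(x)=x_t$ and $g=g_{v_0}$. Then (4.4) follows from Proposition 4.1 and (4.2), and $\mathcal L(g)=2v_0=\log t+O(t^{-1/2})$. This proves the total variation bound. By (C3), a tight family of centred log-concave variables is bounded in every $L^p$, so the moments converge.

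*Part (ii).* The power series of $\arcsin$ has nonnegative coefficients. So $J$ is a positive combination of the functions $e^{-(j+1/2)|w|}$, and its Fourier transform satisfies $\widehat J(k)\ge c/(1+k^2)$. All derivatives of $\widehat J$ are bounded. Thus $\widehat\chi/\widehat J$ is a Schwartz function, and $\chi=\zeta*J$ for a Schwartz function $\zeta$ with $\int\zeta=1$.

Fix distinct $\alpha_i\in(0,1]$ and real numbers $c_i$, not all zero. With $v_i=(\alpha_i-\frac12)\log t$, take
$$\mathcal L(X)=\sum_ic_iX^\chi(\alpha_i)=\sum_ic_i\int\zeta(w)\,\overline X(v_i+w)\,dw,\qquad g=\sum_ic_i\int\zeta(w)\,g_{v_i+w}\,dw .$$
Since $\mathcal S$ is linear, Proposition 4.1 gives the first part of (4.4). The number $g_v(\mathsf s(v'))$ is the projection of $v\wedge v'+v_0$ onto $[0,2v_0]$. Therefore
$$\mathcal L(g)=\log t\,\sum_{i,j}c_ic_j\,(\alpha_i\wedge\alpha_j)+O(1),$$
and the double sum is positive. The Cramér–Wold theorem gives the convergence. The bound on $X^\chi(1)-X_t$ follows from (4.1). ∎

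### 4.2 Linearization of $\mathcal S(g_v)$

Write $\operatorname{Cov}_s$ for the covariance under $\mathbb P_s$, with $X$ frozen, and set
$$\Theta(s)=\mathbb E_s[\psi(X)-\psi(-X)].$$
Proposition 4.1 reduces to an exact computation and the next two lemmas.

**Lemma 4.2.** *Let $\phi$ have bounded variation, with $0\le\phi\le\mathsf v'\mathbf 1_{[t_0,t-t_0]}$, and let $\xi=\int\phi\,dY$. For $s\le t/2$,*
$$\|\operatorname{Cov}_s(\psi(X),\xi)\|_1\le C\Big(\frac{t_0}{s\vee t_0}\Big)^{3/5}.$$

**Lemma 4.3.** *We have $\sup_v\|\overline\Theta(v)\|_1\le Ct^{1/4}$.*

*Proof of Proposition 4.1.* By (4.2) we may assume $|v|\le v_0$. Put $\phi=g_v'$ and $\xi=\int\phi\,dY$. By (C2), $\|\int\phi\,dX\|_2\le C(\int\phi^2)^{1/2}\le Ct^{-1/4}$.

The Cameron–Martin formula for $Y$ gives $\partial_{g_v}M(x)=\mathbb E[\xi\max(Y+x)]$. With (2.2), this becomes
$$\partial_{g_v}\Delta_t(X)=\mathbb E\big[(2X_\tau+\Theta(\tau))\,\xi\big]+\int_0^t\varrho_t(s)\operatorname{Cov}_s\big(\psi(X)-\psi(-X),\xi\big)\,ds. \tag{4.5}$$
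By Lemma 4.2, symmetry and time reversal, the last term has $L^1$ norm at most $C\sqrt{t_0/t}=Ct^{-1/4}$.

For the first term, Lemma A.1(iv) gives the mean drift of the two meanders:
$$\mathbb E_s\xi=\int_0^s\phi(u)\sqrt{\frac{2u}{\pi s(s-u)}}\,du-\int_s^t\phi(u)\sqrt{\frac{2(t-u)}{\pi(t-s)(u-s)}}\,du .$$
Change variables to $v_1=\mathsf v(s)$ and $v_2=\mathsf v(u)$. We have
$$\varrho_t(s)\,ds=\frac{\sqrt{s(t-s)}}{\pi t}\,dv_1,\qquad \phi(u)\,du=\mathbf 1_{[-v_0,v]}(v_2)\,dv_2,\qquad e^{v_1-v_2}-1=\frac{t(s-u)}{u(t-s)} .$$
Consequently
$$\varrho_t(s)\,\mathbb E_s[\xi]\,ds=\sqrt{\frac2{\pi^3t}}\int_{-v_0}^v\frac{\operatorname{sgn}(v_1-v_2)}{\sqrt{e^{|v_1-v_2|}-1}}\,dv_2\,dv_1=m_t\big(J(v_1-v)-J(v_1+v_0)\big)\,dv_1 .$$
The last step uses $J'(w)=-\operatorname{sgn}(w)\,(e^{|w|}-1)^{-1/2}/(4\pi\log2)$. The first term of (4.5) is therefore exactly
$$2m_t\big(\overline X(v)-\overline X(-v_0)\big)+m_t\big(\overline\Theta(v)-\overline\Theta(-v_0)\big).$$
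We conclude with (4.2) and Lemma 4.3, since $m_t\le Ct^{-1/2}$. ∎

In the two remaining proofs we fix $\varepsilon=1/40$. For $s\le t/2$ we put
$$\ell=s\vee t_0,\qquad a=(t\ell)^{1/6},\qquad\text{so that}\qquad a^2/\ell=(t_0/\ell)^{2/3}\le1 .$$
By Proposition 3.1 and Lemma 3.2, for every $p$,
$$\|H_s(R)\|_p\le C_p\,\overline H(R),\qquad \overline H(R):=a\,(1+R/\ell)^{1/6}(1+R/a^2)^\varepsilon. \tag{4.6}$$

### 4.3 Control of the covariance

*Proof of Lemma 4.2.* Let $|\cdot|_p$ be the $L^p$ norm under $\mathbf P_t\otimes\mathbb P_s$.

*Step 1: reduction to one meander.* Under $\mathbb P_s$, we have $\xi=\xi^--\xi^+$ with $\xi^\pm=\int\phi(s\pm r)\,dD_{s\pm r}$. We treat each sign separately. Let $\mathcal M_r=D_{s\pm r}$, let $S$ be its duration, and put $\gamma(r)=\phi(s\pm r)$ and $y_r=X_{s\pm r}-X_s$.

If $s\le t_0$, then $\xi^-=0$. In all other cases $S\ge\ell$, and
$$0\le\gamma(r)\le\frac2{\ell+r}+\frac2{(S-r)\vee t_0}. \tag{4.7}$$

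Let $\mathcal F_r$ be generated by $\mathcal M$ up to time $r$ and by the whole other meander. Let $P_r$ be the maximum defining $\psi(X)$, restricted to the times covered by $\mathcal F_r$. Then $P_r$ is nonnegative and nondecreasing, and $P_S=\psi(X)$. Put $N_r=\mathbb E_s[\xi^\pm\mid\mathcal F_r]-\mathbb E_s\xi^\pm$. For a partition of $[0,S)$ into cells $[r,r']$,
$$\operatorname{Cov}_s(\psi(X),\xi^\pm)=\sum_{\text{cells}}\mathbb E_s\big[(P_{r'}-P_r)\,N_{r'}\big]. \tag{4.8}$$

*Step 2: the martingale.* Put $q(r)=\ell^{-1/2}+((S-r)\vee t_0)^{-1/2}$. We claim that
$$|N_r|_p\le C_p\,q(r)\ \text{ for } r\le S,\qquad |N_r|_p\le C_p\frac{\sqrt{r\wedge\ell}}\ell\ \text{ for } r\le S/2. \tag{4.9}$$
With the notation $d\mathcal M=dB+b\,dr$ and $\beta$ of Appendix A,
$$\mathbb E_s[\xi^\pm\mid\mathcal F_r]=\int_0^r\gamma\,dB+A_r+R_r,$$
where
$$A_r=\int_0^r\gamma(r')\,b_{r'}\,dr',\qquad R_r=\int_r^S\gamma(r')\,\mathbb E_s[b_{r'}\mid\mathcal F_r]\,dr' .$$
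Let $V(r)=\int_r^S\gamma(r')\beta(r,r')\,dr'$. Integrating (4.7) gives $V(r)\le Cq(r)$ and $\int_0^r\gamma^2\le Cq(r)^2$. By Lemma A.1(iv), $0\le R_r\le V(r)$, and $\mathbb E_s[A_r-A_{r_1}\mid\mathcal F_{r_1}]\le V(r_1)\le Cq(r)$ for $r_1\le r$. The moment bound (A.2) then proves the first claim.

For $r\le S/2$ we have $q(r)\le C\ell^{-1/2}$, so it remains to show that $|N_r|_p\le C_p\sqrt r/\ell$. On $[0,3S/4]$ we have $\gamma\le C/\ell$. The same arguments therefore bound the stochastic integral and $A_r$ by $C_p\sqrt r/\ell$ in $L^p$. Finally, Lemma A.1(iv) gives
$$0\le V(r)-R_r\le\int_r^S\gamma(r')\,\beta(r,r')\min\Big(1,\frac{\mathcal M_r^2}{r'-r}\Big)dr'\le\frac{C\mathcal M_r}\ell .$$
For the last inequality, use $\gamma\beta\le C/(\ell\sqrt{r'-r})$ when $r'\le3S/4$, and bound the minimum by $2\mathcal M_r/\sqrt S$ when $r'>3S/4$. Since $|\mathcal M_r|_p\le C_p\sqrt r$, we obtain (4.9).

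*Step 3: summing over cells.* The increment $\delta=P_{r'}-P_r$ is at most $H_s(r')$, and at most the oscillation of $y-\mathcal M$ on the cell. It vanishes unless $\mathcal M\le H_s(r')$ somewhere in the cell. By Hölder's inequality with $p=2/\varepsilon$, the corresponding term of (4.8) has $L^1(\mathbf P_t)$ norm at most
$$|\delta|_p\,|N_{r'}|_p\,\big(\mathbf P_t\otimes\mathbb P_s\big)(\delta\ne0)^{1-\varepsilon}.$$
Let $r_0$ be the number of the form $2^{-k}S$ in $(a^2/4,a^2/2]$. We use three kinds of cells.

*The cell $[0,r_0]$.* By (4.6) and (4.9), it contributes at most $Ca^2/\ell$.

*The cells $[r,2r]$ with $r=r_0,2r_0,\dots,S/4$.* Here $|\delta|_p\le C\overline H(r)$. By Lemma A.1(ii), the probability that $\delta\neq0$ is at most $C\overline H(r)/\sqrt r$. These cells contribute at most
$$C\,\frac{a^2}\ell\sum_r\Big(1+\frac r\ell\Big)^{1/3}\Big(\frac r{a^2}\Big)^{3\varepsilon}\Big(1\wedge\frac\ell r\Big)^{1/2}\le C\Big(\frac{a^2}\ell\Big)^{1-3\varepsilon}.$$

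*The cells $[S-2w,S-w]$ with $w=S/4,S/8,\dots$* Write $\overline H=\overline H(S)$. By (2.3) and Lemma A.1(iv), $|\delta|_p\le C\min(\overline H,\sqrt w)$. By Lemma A.1(iii), the probability that $\delta\neq0$ is at most $C\overline H(\overline H+\sqrt w)/S$. Since $\overline H\geq a$, these cells contribute at most
$$C\,\frac{\overline H^2}S\Big(\frac S{a^2}\Big)^\varepsilon\sum_w\sqrt w\,q(S-w)\le C\,\frac{\overline H^2}S\Big(\frac S{a^2}\Big)^\varepsilon\Big(\sqrt{\frac S\ell}+\log\frac{2S}{t_0}\Big).$$
As $\ell/t_0=(\ell/a^2)^{3/2}$, the last bracket is at most $C\sqrt{S/\ell}\,(\ell/a^2)^\varepsilon$. The contribution is thus at most $C(S/\ell)^{3\varepsilon-1/6}(a^2/\ell)^{1-4\varepsilon}$.

The three contributions add up to at most $C(a^2/\ell)^{9/10}=C(t_0/\ell)^{3/5}$. ∎

### 4.4 Averaging of the local corrections

*Proof of Lemma 4.3.* By time reversal it is enough to treat the times $s\le t/2$. Under $\mathbb P_s$, let
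$$\psi_d(x)=\max_{|r-s|\le d}(x_r-x_s-D_r).$$
Splitting $\{|r-s|>d\}$ into dyadic intervals and using Lemma A.1(ii), we get
$$\mathbb E_s[\psi(X)-\psi_d(X)]\le C\sum_{k\ge0}\frac{H_s(2^{k+1}d)^2}{\sqrt{2^kd}} .$$
By (4.6), for $a^2\le d\le\ell$,
$$\big\|\mathbb E_s[\psi(X)-\psi_d(X)]\big\|_1\le C\,\frac{a^2}{\sqrt d}\Big(\frac d{a^2}\Big)^{2\varepsilon}. \tag{4.10}$$
With $d=a^2$ and $\psi_d(X)\le H_s(d)$, this gives $\|\Theta(s)\|_1\le Ca$. That bound is $O(t^{1/4})$ when $s\le 200\,t_0$.

Now cut the $v$-axis into unit intervals. The suprema of a translate of $J$ over these intervals have a bounded sum, and $\mathsf v'(s)\le2/s$. So it suffices to prove
$$\Big\|\frac1L\int_I\omega(s)\,\Theta(s)\,ds\Big\|_1\le Ct^{1/4} \tag{4.11}$$
whenever $L\ge64t_0$, $I\subset[L,3L]\cap[0,t/2]$ and $0\le\omega\le1$.

From now on take $a=(tL)^{1/6}$, which changes its value on $I$ by a bounded factor. Put $T=a\sqrt L$, so that $4a^2\le T\le L/4$.

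*Short cells.* Fix $s\in I$, and cover $\{a^2\le|r-s|\le L/4\}$ by cells $Q$ of length $a^2$. Let $d_Q$ be the distance from $Q$ to $s$, and let $H_Q=\max_Q|X_r-X_s|$. Proposition 3.1, (C3) and (2.3) give $\|H_Q\|_p\le C_pa$. Both meanders have duration at least $L$, so Lemma A.1(iii) gives
$$\mathbb P_s\big(\min_QD\le H_Q\big)\le C\,(H_Q^2+a^2)\,H_Q\,d_Q^{-3/2}. \tag{4.12}$$
A cell can contain the maximizer of $X_r-X_s-D_r$ only on this event, and the maximum is then at most $H_Q$.

*Truncation.* Multiply (4.12) by $H_Q$ and sum over the cells meeting $\{|r-s|\ge T\}$. Add (4.10) with $d=L/4$. Since $2\varepsilon<1/4$, we find
$$\big\|\mathbb E_s[\psi(X)-\psi_T(X)]\big\|_1\le\frac{Ca^2}{\sqrt T}+\frac{Ca^2}{\sqrt L}\Big(\frac L{a^2}\Big)^{2\varepsilon}\le\frac{Ca^2}{\sqrt T}=Ct^{1/4}. \tag{4.13}$$

*Variance.* Let $G(x)=L^{-1}\int_I\omega(s)\,\mathbb E_s\psi_T(x)\,ds$. Let $r^*$ be the maximizer in $\psi_T(X)$. Given $D$, it maximizes a Brownian motion plus a continuous function, so it is almost surely unique [16, Lemma 2.6]. Then $\partial_g\psi_T(X)=g(r^*)-g(s)$, and so
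$$|\nabla_rG(X)|\le\frac1L\int_I\mathbb P_s\big(|r^*-s|\ge|r-s|\big)\,ds .$$
Summing (4.12) over cells gives $\|\mathbb P_s(|r^*-s|\ge d)\|_2\le Ca/\sqrt d$ for $d\ge 2a^2$. The same bound is trivial for smaller $d$, and the probability vanishes for $d>T$. Therefore $\|\nabla_rG\|_2\le Ca\sqrt T/L$, and $\nabla_rG=0$ outside an interval of length $3L$. By (C4),
$$\operatorname{Var}_{\mathbf P_t}(G)\le Ca^2T/L=C\sqrt t .$$
Since $G(X)$ and $G(-X)$ have the same law, $\|G(X)-G(-X)\|_2\le Ct^{1/4}$. Together with (4.13), this proves (4.11). ∎

## Appendix A. Estimates for the Brownian meander

Let $h(v,y)=\operatorname{erf}(y/\sqrt{2v})$ be the probability that a Brownian motion started at $y>0$ stays positive for time $v$. This function is concave in $y$, and it is at most $y\sqrt{2/(\pi v)}$.

We recall the following from [13, 15]. A meander $\mathcal M$ of duration $S$ is a Markov process, and $\mathcal M_r$ has density
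$$\sqrt S\,r^{-3/2}\,y\,e^{-y^2/2r}\,h(S-r,y). \tag{A.1}$$
Given $\mathcal M_r=y$, it continues as a Brownian motion conditioned to stay positive for time $S-r$. Thus $d\mathcal M=dB+b_r\,dr$, where $B$ is a Brownian motion and
$$b_r=\partial_y\log h(S-r,\mathcal M_r)\in[0,1/\mathcal M_r].$$
On $[0,K]$, its law has density $\sqrt{\pi S/2}\,h(S-K,\mathbf B_K)/\mathbf B_K$ with respect to that of a BES$_3$.

We also use Kac's moment bound. If $A_r=\int_0^r\alpha$ with $\alpha\ge0$ adapted, and $\mathbb E[A_r-A_{r_1}\mid\mathcal F_{r_1}]\le\lambda$ for all $r_1\le r$, then
$$\mathbb E[A_r^p]\le p!\,\lambda^p\qquad(p\in\mathbb N). \tag{A.2}$$
This follows by writing $A_r^p$ as an ordered integral and conditioning successively.

**Lemma A.1.**

*(i) The meander can be coupled below a BES$_3$. On $[0,K]$, its density with respect to a BES$_3$ is at most $(1-K/S)^{-1/2}$.*

*(ii) For $0<r\le S$ and $H>0$, we have $\mathbb P(\min_{[r,S]}\mathcal M\le H)\le CH/\sqrt r$.*

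*(iii) For $r,w>0$ with $r+w<S$,*
$$\mathbb P\big(\min_{[r,r+w]}\mathcal M\le H\big)\le C\,\frac{\sqrt S}{r^{3/2}}\,(H^2+w)\min\Big(1,\frac H{\sqrt{S-r-w}}\Big).$$

*(iv) For $0\le r<r'<S$, put $\beta(r,r')=\sqrt{\dfrac{2(S-r')}{\pi(S-r)(r'-r)}}$. Then*
$$e^{-y^2/(2(r'-r))}\,\beta(r,r')\le\mathbb E[b_{r'}\mid\mathcal M_r=y]\le\beta(r,r').$$
*In particular $\mathbb Eb_{r'}=\beta(0,r')$. The oscillation of $\mathcal M$ on an interval of length $w$ has $L^p$ norm at most $C_p\sqrt w$.*

*Proof.* (i) Drive a BES$_3$ by the same $B$. Whenever the meander is above it, the meander has the smaller drift, so their difference never becomes positive. The density bound follows from the bound on $h$.

(ii) Given $\mathcal M_r=y>H$, the meander stays above $H$ with probability $h(S-r,y-H)/h(S-r,y)$. By concavity this is at least $1-H/y$. So the probability in (ii) is at most $H\,\mathbb E[1/\mathcal M_r]$, and (A.1) gives $\mathbb E[1/\mathcal M_r]\le C/\sqrt r$.

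(iii) A Brownian motion started at $y$ visits $[0,H]$ within time $w$, and stays positive until time $S-r$, with probability at most
$$e^{-(y-H)_+^2/2w}\,h(S-r-w,H).$$
Integrate this against $\sqrt S\,r^{-3/2}\,y\,dy$.

(iv) Put
$$\alpha=\frac y{\sqrt{2(S-r)}},\qquad \alpha'=\alpha\sqrt{\frac{S-r'}{r'-r}},\qquad \mathsf e(x)=\int_0^1e^{-x^2z^2}dz .$$
Integrating $\partial_yh(S-r',\cdot)$ against the kernel of Brownian motion killed at $0$ gives
$$\mathbb E[b_{r'}\mid\mathcal M_r=y]=\sqrt{\frac2{\pi(S-r)}}\;e^{-\alpha^2}\,\frac{\operatorname{erf}(\alpha')}{\operatorname{erf}(\alpha)}=\beta(r,r')\,e^{-\alpha^2}\,\frac{\mathsf e(\alpha')}{\mathsf e(\alpha)} .$$
Now use $e^{-x^2}\le\mathsf e(x)\le1$ and $\alpha^2+\alpha'^2=y^2/(2(r'-r))$. The case $r=0$, $y=0$ follows directly from (A.1). The bound on the oscillation follows from (A.2), since $\beta(r,r')\le(r'-r)^{-1/2}$. ∎

The last estimate is a special case of classical results on moving boundaries [24]. We include a short proof.

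**Lemma A.2.** *For every $K>0$ there is $c>0$ such that, for all $R\geq 0$,*
$$\mathbb P\big(Y_r\le2K-K(1+r)^{1/4}\text{ for all }r\le R\big)\ge c\,(1+R)^{-1/2}.$$

*Proof.* Let $f(r)=K((1+r)^{1/4}-1)$ and $E=\{\max_{[0,R]}Y\le K\}$. By the Cameron–Martin formula and Jensen's inequality, the probability is at least
$$\mathbb P(E)\,\exp\Big(\mathbb E\Big[\int_0^Rf'\,dY\,\Big|\,E\Big]-\frac12\int_0^\infty f'^2\Big).$$
Given $E$, the process $K-Y$ is a Brownian motion conditioned to stay positive. By the computation in Lemma A.1(iv), its mean drift at time $r$ is at most $r^{-1/2}$. The integrals $\int_0^\infty f'(r)r^{-1/2}dr$ and $\int_0^\infty f'^2$ are finite, and $\mathbb P(E)\ge c(1+R)^{-1/2}$. ∎

## References

[1] L. Anton, A. J. Bray. Approach to asymptotic behaviour in the dynamics of the trapping reaction. *J. Phys. A* 37 (2004). arXiv:cond-mat/0401148.

[2] L. Anton, R. A. Blythe, A. J. Bray. Spatial fluctuations of a surviving particle in the trapping reaction. *J. Phys. A* 38 (2005). arXiv:cond-mat/0408584.

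[3] S. Athreya, A. Drewitz, R. Sun. Subdiffusivity of a random walk among a Poisson system of moving traps on $\mathbb Z$. *Math. Phys. Anal. Geom.* 20 (2017).

[4] S. Athreya, A. Drewitz, R. Sun. Random walk among mobile/immobile traps: a short review. In *Sojourns in Probability Theory and Statistical Physics III* (2019).

[5] C. Borell. Convex measures on locally convex spaces. *Ark. Mat.* 12 (1974).

[6] N. Bouchot. Scaling limit of a one-dimensional polymer in a repulsive i.i.d. environment. arXiv:2305.07727.

[7] R. A. Blythe, A. J. Bray. Survival probability of a diffusing particle in the presence of Poisson-distributed mobile traps. arXiv:cond-mat/0209353 (a longer account of [10]).

[8] M. Bramson, J. L. Lebowitz. Asymptotic behavior of densities in diffusion-dominated annihilation reactions. *Phys. Rev. Lett.* 61 (1988).

[9] H. J. Brascamp, E. H. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22 (1976).

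[10] A. J. Bray, R. A. Blythe. Exact asymptotics for one-dimensional diffusion with mobile traps. *Phys. Rev. Lett.* 89 (2002).

[11] A. J. Bray, S. N. Majumdar, R. A. Blythe. Formal solution of a class of reaction-diffusion models: evolution of a single particle. *Phys. Rev. E* 67 (2003).

[12] A. Drewitz, J. Gärtner, A. F. Ramírez, R. Sun. Survival probability of a random walk among a Poisson system of moving traps. In *Probability in Complex Physical Systems* (2012).

[13] R. Durrett, D. Iglehart, D. Miller. Weak convergence to Brownian meander and Brownian excursion. *Ann. Probab.* 5 (1977).

[14] D. Feyel, A. S. Üstünel. The notion of convexity and concavity on Wiener space. *J. Funct. Anal.* 176 (2000).

[15] J.-P. Imhof. Density factorizations for Brownian motion, meander and the three-dimensional Bessel process, and applications. *J. Appl. Probab.* 21 (1984).

[16] J. Kim, D. Pollard. Cube root asymptotics. *Ann. Statist.* 18 (1990).

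[17] L. Lovász, S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Structures Algorithms* 30 (2007).

[18] B. Maurey. Some deviation inequalities. *Geom. Funct. Anal.* 1 (1991).

[19] I. Nourdin, G. Peccati. *Normal Approximations with Malliavin Calculus.* Cambridge University Press (2012).

[20] M. Öz. Subdiffusivity of Brownian motion among a Poissonian field of moving traps. *ALEA* 16 (2019), 33–47.

[21] Y. Peres, A. Sinclair, P. Sousi, A. Stauffer. Mobile geometric graphs: detection, coverage and percolation. *Probab. Theory Related Fields* 156 (2013).

[22] T. Royen. A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. *Far East J. Theor. Stat.* 48 (2014).

[23] M. Sellke. Almost quartic lower bound for the Fröhlich polaron's effective mass via Gaussian domination. *Duke Math. J.* 173 (2024).

[24] K. Uchiyama. Brownian first exit from and sojourn over one sided moving boundary and application. *Z. Wahrsch. Verw. Gebiete* 54 (1980).
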